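\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Stable classification without convexity]{Stable symplectic classification does not require convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symplectic manifold of bounded geometry with a complete Liouville field becomes Weinstein after stabilization. We also classify the stabilizations of closed symplectic manifolds whose symplectic class is a sum of products of degree one classes.
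\end{abstract}

\maketitle

\section{Introduction}

\subsection{Convexity and bounded geometry}

A vector field $Z$ on a symplectic manifold $(V,\om)$ is a \emph{Liouville field} if $\iota(Z)\om$ is a primitive of $\om$. A compact domain is a \emph{Liouville domain} for this primitive if $Z$ points strictly outward along its boundary. Following \cite{EG}, we call $V$ \emph{convex} if it has a complete Liouville field and an exhaustion by Liouville domains for that field. It is \emph{Weinstein} if the field can be taken gradient-like for an exhausting Morse function, and \emph{subcritical} if moreover all indices are less than $\frac12\dim V$.

We call a tensor on a Riemannian manifold \emph{bounded} if it and each of its covariant derivatives have bounded norm. A symplectic manifold has \emph{bounded geometry} if it carries a metric with positive injectivity radius for which the curvature tensor, $\om$ and $\om^{-1}$ are bounded. The basic examples are coverings of closed symplectic manifolds. On such a covering, a primitive of at most linear growth gives a complete Liouville field. However, it gives no convex hypersurfaces, and its backward trajectories may go to infinity.

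\subsection{Stabilization}

The \emph{stabilizations} of $V$ are the products $V\times\R^{2k}$ with the standard symplectic space. A homotopy equivalence $h\colon V\to V'$ is \emph{tangential} if $h^*TV'$ and $TV$ are stably isomorphic complex vector bundles.

Eliashberg and Gromov \cite{EG} proved a symplectic version of Mazur's theorem \cite{Ma}: the stabilization of a convex manifold by $\R^4$ depends only on its dimension and tangential homotopy type. Eliashberg, Ogawa and Yoshiyasu \cite{EOY} proved that stabilizing by $\R^2$ makes a convex manifold Weinstein under a natural bound on Morse indices. Both arguments begin by shrinking a compact set into a neighborhood of a compact core. This step is unavailable on a general covering. It is also unavailable on the stabilization of a closed manifold, which is not even exact. We treat these two situations.

\subsection{Main results}

All symplectic manifolds below are connected and of positive dimension.

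\begin{theorem}\label{thm:open}
Let $V$ be a $2n$-dimensional symplectic manifold of bounded geometry which has a complete Liouville field. Then $V\times\R^{2k}$ is convex for $k\geq4n$, and subcritical Weinstein for $k\geq4n+1$. If $V$ is contractible and $k\geq4n+1$, then $V\times\R^{2k}$ is symplectomorphic to the standard $\R^{2n+2k}$.
\end{theorem}

\begin{corollary}\label{cor:cover}
Let $(M,\om)$ be a closed $2n$-dimensional symplectic manifold. Suppose that $\om$ vanishes on $\pi_2(M)$ and that the Dehn function of $\pi_1(M)$ is at most quadratic. Then the universal cover of $M\times T^{2k}$ is subcritical Weinstein for $k\geq4n+1$. If $M$ is aspherical, this cover is the standard $\R^{2n+2k}$.
\end{corollary}

Here $T^{2k}$ has its standard form. The condition on $\pi_1(M)$ holds for hyperbolic, CAT(0) and automatic groups. Thus the last assertion applies to \emph{every} symplectic form on a closed manifold which admits a metric of nonpositive curvature.

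\begin{remark}
\begin{enumerate}
\item McDuff \cite{Mc} proved that complete simply connected K\"ahler manifolds of nonpositive curvature are standard; see \cite{CG} for recent work on the almost K\"ahler version. Corollary~\ref{cor:cover} needs stabilization, but assumes no curvature condition. Hu and Shende \cite{HS} compare an exact form with a Liouville structure given in advance, under a taming condition. Tame manifolds with forward complete Liouville fields appear in \cite{CS}.
\item Stabilization cannot be omitted from Theorem~\ref{thm:open}, even if $V$ is diffeomorphic to a Weinstein manifold, see \cite{Xu}.
\item Bounded geometry cannot be omitted either. Some symplectizations $V$ contain a closed exact Lagrangian $L$, see \cite{Mu}. The Liouville flow displaces $L$ by an exact isotopy, so $L$ has finite displacement energy $e$. The product of $L$ with $k$ circles, each enclosing area $a>e$, has displacement energy at most $e$, and all disks which it bounds have area in $a\mathbb Z$. By Chekanov's theorem \cite{Ch}, $V\times\R^{2k}$ is not convex.
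\end{enumerate}
\end{remark}

The same construction, carried out in a family, applies to closed manifolds. Call a class in $H^2(M;\R)$ \emph{decomposable} if it is a sum of cup products of classes in $H^1(M;\R)$. Every degree two class on a product of closed oriented surfaces of positive genus is decomposable. The property passes to pullbacks, and in particular to submanifolds and branched covers.

\begin{theorem}\label{thm:closed}
Let $(M,\om)$ and $(M',\om')$ be closed symplectic manifolds, and suppose that $[\om]$ is decomposable. Let $h\colon M\to M'$ be a tangential homotopy equivalence with $h^*[\om']=[\om]$. Then for all sufficiently large $k$ the map $h\times\id$ is homotopic to a symplectomorphism
\[
M\times\R^{2k}\longrightarrow M'\times\R^{2k}.
\]
\end{theorem}

Conversely, a symplectomorphism of stabilizations induces such an $h$. So the theorem is a complete stable classification of these manifolds.

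\begin{corollary}\label{cor:four}
Two symplectic forms in the same decomposable class on a closed $4$-manifold have symplectomorphic stabilizations. In particular, every symplectic form on $T^4$ is stably symplectomorphic to a linear one. The same holds for every symplectic form on $T^{2n}$ with vanishing Chern classes.
\end{corollary}

\begin{proof}
Cohomologous symplectic forms on a closed $4$-manifold have the same $c_1$, as a consequence of Taubes' work, see \cite{Sa}. They also have the same $c_2$, and these two classes determine a complex bundle over a $4$-complex stably. The $K$-theory of a torus is torsion free, so a bundle over it with vanishing Chern classes is stably trivial. In each case apply Theorem~\ref{thm:closed} to $h=\id$.
\end{proof}

Stabilization does lose information about closed manifolds.

\begin{theorem}\label{thm:cancel}
There are closed symplectic $6$-manifolds $M$ and $M'$ which are not symplectomorphic, while $M\times\R^{2k}$ and $M'\times\R^{2k}$ are symplectomorphic for large $k$.
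\end{theorem}

We do not know whether $k=1$ suffices for the convexity statement in Theorem~\ref{thm:open}. Nor do we know whether Corollary~\ref{cor:cover} and Theorem~\ref{thm:closed} hold for all forms vanishing on $\pi_2$.

\subsection*{Plan of the paper}

Section~\ref{sec:flex} collects the $h$-principles which we use. Section~\ref{sec:scaling} introduces a substitute for the Liouville flow on non-exact manifolds. Section~\ref{sec:model} contains the main construction: a Hamiltonian shear makes the added coordinates record the approximate position in $V$, and we then contract $V$ toward the recorded point. Theorems~\ref{thm:open}, \ref{thm:closed} and \ref{thm:cancel} are proved in Sections~\ref{sec:open}, \ref{sec:closed} and \ref{sec:cancel}.

\section{Recollection of $h$-principles}\label{sec:flex}

\subsection{Weinstein structures}

We need flexible Weinstein manifolds only through the following two results.

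\begin{theorem}[Eliashberg--Ogawa--Yoshiyasu \cite{EOY}]\label{thm:EOY}
Let $X$ be a convex manifold of dimension $2d-2\geq4$ with an exhausting Morse function whose indices are at most $d$. Then $X\times\R^2$ is flexible Weinstein.
\end{theorem}

\begin{theorem}[Cieliebak--Eliashberg \cite{CE}]\label{thm:CE}
On an open manifold of dimension $2d\geq6$, fix a homotopy class of non-degenerate $2$-forms. Every exhausting Morse function with indices at most $d$ belongs to a flexible Weinstein structure in this class. Any two flexible Weinstein structures in this class are symplectomorphic.
\end{theorem}

\subsection{Neighborhoods of isotropic submanifolds}

\begin{theorem}[Gromov \cite{Gr}, see also \cite{EM}]\label{thm:Gromov}
Let $X'$ be an exact symplectic manifold and $\Gamma$ a compact manifold, possibly with boundary, such that $2\dim\Gamma+2\leq\dim X'$. Every isotropic monomorphism $T\Gamma\to TX'$ is homotopic, through such monomorphisms, to the differential of an isotropic embedding. A path of isotropic monomorphisms joining two such differentials is homotopic, with fixed ends, to the differential of a path of isotropic embeddings.
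\end{theorem}

This is the $h$-principle for isotropic immersions combined with general position. We need its consequence for families of forms.

Let $\Omega_t$ and $\Omega'_t$, $t\in[0,1]$, be smooth families of symplectic forms on manifolds $X$ and $X'$ of equal dimension, with $\Omega_0$ and $\Omega'_0$ exact. A \emph{formal map} is a fiberwise symplectic isomorphism $(TX,\Omega_0)\to(TX',\Omega'_0)$ covering a map which pulls $[\Omega'_t]$ back to $[\Omega_t]$ for all $t$. We use the same term over subsets of $X$.

Let $\Gamma$ be a compact domain in an isotropic submanifold of $(X,\Omega_0)$, with $2\dim\Gamma+2\leq\dim X$. A \emph{germ along $\Gamma$} is a smooth family of embeddings $e_t$ of a neighborhood of $\Gamma$ into $X'$, defined for small $t\geq0$, with $e_t^*\Omega'_t=\Omega_t$.

\begin{lemma}\label{lem:germ}
Every formal map is homotopic near $\Gamma$ to $de_0$ for some germ $e$. If $de_0$ and $de'_0$ are homotopic as formal maps near $\Gamma$, then the germs $e$ and $e'$ are joined by a path of germs.
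\end{lemma}

\begin{proof}
We work with a slightly larger domain and restrict to $\Gamma$ at the end. Let $\Phi$ be a formal map. The symplectic group acts transitively on isotropic frames, so the homotopy of $\Phi|_{T\Gamma}$ given by Theorem~\ref{thm:Gromov} lifts to a homotopy of $\Phi$. We may thus assume that $\Phi=df$ at the points of $\Gamma$, for a smooth embedding $f$ of a neighborhood.

The forms $f^*\Omega'_t-\Omega_t$ are exact, and for $t=0$ they vanish at the points of $\Gamma$. Choose primitives $\beta_t$ using the radial homotopy operator of a tubular neighborhood and a fixed linear choice of primitives for exact forms on $\Gamma$. Then $\beta_0$ vanishes at the points of $\Gamma$. Hence Moser's argument for $\Omega_t+\tau d\beta_t$, $\tau\in[0,1]$, works near $\Gamma$ for small $t$, and corrects $f$ to a germ $e$. For $t=0$ the correcting isotopy fixes $\Gamma$ and has symplectic differential there. So $de_0$ is homotopic to $\Phi$.

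For the second assertion, use the second part of Theorem~\ref{thm:Gromov} in the same way. It gives smooth embeddings $f^s_t$ with $f^0_t=e_t$ and $f^1_t=e'_t$, such that $df^s_0$ is symplectic at the points of $\Gamma$. Apply the above correction with the parameter $s$. The primitives vanish for $s=0,1$, so the ends do not change.
\end{proof}

\section{Scalings of symplectic manifolds}\label{sec:scaling}

A \emph{scaling} of $(V,\om)$ consists of a closed $2$-form $\eta$ and a smooth family of $1$-forms $\lambda_t$, $t\in[0,1]$, with the following properties.
\begin{enumerate}
\item[(S1)] The forms $\om_t=t\eta+d\lambda_t$ are symplectic, and $\om_1=\om$.
\item[(S2)] For some metric with positive injectivity radius and bounded curvature tensor, the tensors $\om_t$, $\om_t^{-1}$ and $\p_t\om_t$ are bounded uniformly in $t$.
\item[(S3)] Define a field $Z=Z_t+t\p_t$ on $V\times[0,1]$ by
\begin{equation}\label{eq:Z}
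\iota(Z_t)\om_t=\lambda_t-t\p_t\lambda_t .
\end{equation}
For every $s\geq0$ its flow $Z^{-s}$ is a diffeomorphism from $V\times[0,1]$ onto $V\times[0,e^{-s}]$.
\end{enumerate}
Equation \eqref{eq:Z} gives $L_{Z_t}\om_t+t\p_t\om_t=\om_t$. Therefore
\begin{equation}\label{eq:conformal}
(Z^{-s})^*\om_{e^{-s}t}=e^{-s}\om_t\quad\text{on }V\times\{t\}.
\end{equation}

A manifold as in Theorem~\ref{thm:open} has the \emph{constant scaling} $\eta=0$, $\lambda_t=\lambda$, where $\lambda$ is dual to the complete Liouville field. In this case the variable $t$ can be ignored throughout. Our second example extends an observation of Polterovich on linear forms on $T^2\times\R^2$, see \cite{Gu}.

\begin{lemma}\label{lem:scaling}
If $M$ is closed and $[\om]$ is decomposable, then $M\times\R^{2m}$ has a scaling for all sufficiently large $m$.
\end{lemma}

\begin{proof}
Using the coordinates of an embedding into Euclidean space, one writes any exact $2$-form on $M$ as a finite sum of terms $df\wedge dg$. Hence $\om=\sum_{i=1}^m\alpha_i\wedge\beta_i$ with closed $1$-forms $\alpha_i,\beta_i$, some of which may be zero. For any real $c$ the form
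\[
\sigma_c=\om+\sum_i(dx_i-c\alpha_i)\wedge(dy_i+c\beta_i)
\]
on $M\times\R^{2m}$ is closed. It is non-degenerate, being the image of the product form $\sigma_0$ under an automorphism of the tangent bundle. Expanding, we get
\[
\sigma_c=(1-c^2)\om+d\sum_i\bigl(x_i\,dy_i+c(x_i\beta_i+y_i\alpha_i)\bigr).
\]
Thus $\om_t:=\sigma_{1-t}/(2-t)$ equals $t\om+d\lambda_t$, where
\[
\lambda_t=\frac1{2-t}\sum_i\bigl(x_i\,dy_i+(1-t)(x_i\beta_i+y_i\alpha_i)\bigr).
\]
This proves (S1). The forms $\om_t$ are invariant under translations of $\R^{2m}$, so (S2) holds for a product metric. The fields $Z_t$ grow at most linearly, which gives (S3).
\end{proof}

\section{Contraction along an immersion}\label{sec:model}

In this section $V$ is a $2n$-dimensional manifold with a scaling, $N\geq4n$, and $X=V\times\R^N\times\R^N$ has coordinates $(v,q,p)$. We give $X$ the scaling
\[
\Lambda_t=\lambda_t+\tfrac12(p\,dq-q\,dp),\qquad
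\Omega_t=\om_t+dp\wedge dq,
\]
and from now on write $Z$ for its field. Constants in the $O$-notation are uniform over $V$ and $t$.

\subsection{A uniform tube}

\begin{lemma}\label{lem:immersion}
There is a map $j\colon V\to\R^N$, bounded with all its derivatives, such that $|dj(\xi)|\geq|\xi|$ for all $\xi\in TV$.
\end{lemma}

\begin{proof}
Take $a$ smaller than a third of the injectivity radius, and a maximal $a$-separated set in $V$. The $a$-balls about its points cover $V$. By bounded geometry the set splits into finitely many classes such that the $2a$-balls about the points of one class are disjoint.

Start with $j=0$ and treat the classes in turn. Suppose that $|dj(\xi)|\geq c|\xi|$, $c>0$, on the $a$-balls of the earlier classes. In normal coordinates $z$ about each point $x$ of the next class, add $\chi(z)L_xz$ to $j$. Here $\chi$ is a fixed cut-off, equal to $1$ near $\{|z|\leq a\}$ and supported in $\{|z|<2a\}$, and $L_x$ is linear with $\|L_x\|\leq\kappa$. For small $\kappa$ the earlier estimate survives with $c/2$.

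Non-injective linear maps $\R^{2n}\to\R^N$ have codimension $N-2n+1>2n$. Hence for every $C^2$ map $f$ the number
\[
\max_{\|L\|\leq\kappa}\ \min_{|z|\leq a,\ |\xi|=1}|(df_z+L)\xi|
\]
is positive. It depends continuously on $f$, and the maps $j\circ\exp_x$ lie in a $C^2$-compact set. So we can choose the $L_x$ to give a lower bound independent of $x$. After the last class, multiply $j$ by a large constant.
\end{proof}

For $r>0$ put
\begin{align*}
U&=\{u=(x,q)\in V\times\R^N\mid q-j(x)\perp dj(T_xV),\ |q-j(x)|<r\},\\
E&=\{(u,\xi)\mid u=(x,q)\in U,\ \xi\in T_xV,\ |\xi|\leq r\}.
\end{align*}
Thus $U$ is a normal disk bundle of $j$, and $\dim U=N$.

\begin{lemma}\label{lem:tube}
For all sufficiently small $r$ the following statements hold.
\begin{enumerate}
\item The projection $q\colon U\to\R^N$ is a local diffeomorphism.
\item The map $(u,\xi)\mapsto(\exp_x\xi,q)$ embeds $E$ into $V\times\R^N$.
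\item For some $\varepsilon>0$ the interior of its image contains all $(v,q)$ with $|q-j(v)|\leq\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orthogonality condition says that $x$ is a critical point of $F_q=\frac12|q-j|^2$. In normal coordinates the Hessian of $F_q$ is $\langle dj,dj\rangle-\langle q-j,d^2j\rangle$. So there is $r_0>0$ such that this Hessian is at least $\frac12\id$ on the $r_0$-ball about $v$ whenever $|q-j(v)|\leq r_0$.

Let $2r<r_0$. Non-degeneracy of the critical point gives (1), and shows that the map in (2) is a local diffeomorphism. Uniqueness of the critical point in such a ball shows that the map is injective. If $|q-j(v)|\leq\varepsilon$, the gradient of $F_q$ at $v$ is $O(\varepsilon)$. Then $F_q$ has a minimum in the ball at distance $O(\varepsilon)$ from $v$, which gives (3).
\end{proof}

We identify $E$ with its image, so that $E\times\R^N\subset X$. The map $j$ need not be injective: the coordinate $v$ separates its sheets.

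\subsection{The contracting field}

Let $\pi,\pr\colon E\to V$ send $(u,\xi)$ to $x$ and to $\exp_x\xi$, respectively. Let $I$ be the homotopy operator of $\exp_x(\tau\xi)$, $\tau\in[0,1]$. Then
\[
\pr^*\lambda_t=\pi^*\lambda_t+\theta_t+d(I\lambda_t),\qquad\theta_t:=I(d\lambda_t).
\]
The form $\theta_t$ vanishes at points with $\xi=0$. By Lemma~\ref{lem:tube}(1) we can write $\pi^*\lambda_t=a_t(u)\,dq$. Replace $p$ by the coordinate
\[
P=p+a_t(u).
\]
We have no bound on $\lambda_t$, and this substitution removes the need for one. The form $\mu_t:=\theta_t+P\,dq$ differs from $\Lambda_t$ by an exact form, and
\begin{equation}\label{eq:Omega}
\Omega_t=t\,\pr^*\eta+d\mu_t=\pr^*\om_t-\pi^*d\lambda_t+dP\wedge dq .
\end{equation}
Working in the coordinates $(u,\xi,P,t)$, define a field $Y=Y_t+t\p_t$ by
\begin{equation}\label{eq:Y}
\iota(Y_t)\Omega_t=\mu_t-t\p_t\mu_t=\theta_t-t\p_t\theta_t+P\,dq .
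\end{equation}
The computation of Section~\ref{sec:scaling} shows that its flow satisfies \eqref{eq:conformal} for the forms $\Omega_t$, wherever it is defined. Denote the components of $Y_t$ by $\dot u,\dot\xi,\dot P$.

\begin{lemma}\label{lem:field}
If $r$ and $t_0>0$ are sufficiently small, then on $E\times\R^N\times[0,t_0]$ we have
\[
\dot u=0,\qquad\langle\dot\xi,\xi\rangle\geq\tfrac14|\xi|^2,\qquad\dot P=P+b(u,\xi,t),
\]
where $b$ is smooth and vanishes for $\xi=0$.
\end{lemma}

\begin{proof}
Evaluate \eqref{eq:Y} on the $P$-directions and use \eqref{eq:Omega}. This gives $dq(Y_t)=0$, and hence $\dot u=0$.

Next restrict \eqref{eq:Y} to the ball $\{|\xi|\leq r\}$ with $u$ and $P$ fixed. Since $d\lambda_t-t\p_td\lambda_t=\om_t-t\p_t\om_t$, we find that $\iota(\dot\xi)\exp_x^*\om_t$ is the radial primitive of $\exp_x^*(\om_t-t\p_t\om_t)$. By (S2) this primitive is $\frac12\iota(\xi)\om_t(x)+O(|\xi|^2+t|\xi|)$. Therefore
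\[
\dot\xi=\tfrac12\xi+O(|\xi|^2+t|\xi|),
\]
which gives the second assertion.

The remaining part of \eqref{eq:Y} reads
\[
(\dot P-P)\,dq=\theta_t-t\p_t\theta_t-\iota(\dot\xi)\pr^*\om_t .
\]
The right-hand side does not depend on $P$ and vanishes for $\xi=0$.
\end{proof}

We fix such $r$ and $t_0$.

\subsection{Moving compact sets into the tube}

Our convention for Hamiltonian fields is $\iota(X_H)\Omega_t=-dH$. On each level $(X,\Omega_t)$ consider the flow $S^\tau$ of the function
\[
H(v,q,p)=\langle p,j(v)\rangle .
\]
Its equations give $\dot p=0$, $\dot q=j(v)$ and $|\dot v|=O(|p|)$, so the flow is complete.

\begin{lemma}\label{lem:shear}
For every compact $A\subset X$ and all sufficiently large $s$,
\[
S^1\circ Z^{-s}(A\times[0,1])\subset\Int E\times\R^N\times[0,t_0].
\]
\end{lemma}

\begin{proof}
The map $Z^{-s}$ multiplies $t$ by $e^{-s}$ and $(q,p)$ by $e^{-s/2}$. So for any $\delta>0$ and large $s$ we have $t\leq t_0$ and $|q|,|p|\leq\delta$ on $Z^{-s}(A\times[0,1])$. We do not control where this set lies in $V$. But along a trajectory of $S^\tau$ which starts at any such point,
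\[
|q(1)-j(v(1))|\leq\delta+\int_0^1|j(v(\tau))-j(v(1))|\,d\tau=O(\delta).
\]
Now apply Lemma~\ref{lem:tube}(3).
\end{proof}

\section{Proof of Theorem~\ref{thm:open}}\label{sec:open}

We apply Section~\ref{sec:model} to the constant scaling and omit $t$.

\begin{lemma}\label{lem:domain}
Every compact $A\subset X$ lies in the interior of a Liouville domain for a primitive of the form $\Lambda+dF$.
\end{lemma}

\begin{proof}
Let $\psi=S^1\circ Z^{-s}$ be given by Lemma~\ref{lem:shear}. It is a diffeomorphism of $X$, and $e^s\psi^*\Lambda-\Lambda$ is exact. So it suffices to prove the lemma for $\psi(A)$.

Choose a compact domain $U_0\subset U$ with smooth boundary, and then $R$, such that $\psi(A)$ lies in the interior of
\[
D=\{u\in U_0,\ |\xi|\leq r,\ |P|\leq R\}
\]
and $|b|<R$ on $D$. By Lemma~\ref{lem:field}, the Liouville field $Y$ of $\mu$ points strictly outward along the faces $\{|\xi|=r\}$ and $\{|P|=R\}$. It is tangent to the face $\{u\in\p U_0\}$.

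Take a vector field $w$ on $U$ which points outward along $\p U_0$, and put $G=\langle P,dq(w)\rangle$. The $u$-component of $X_G$ is $w$. Hence for small $\kappa>0$ the field $Y+\kappa X_G$ points strictly outward along all faces of $D$. It is dual to $\mu-\kappa\,dG$, which differs from $\Lambda$ by an exact form. Rounding the corners of $D$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
We construct an exhaustion $D_1\subset D_2\subset\cdots$ of $X$ and compactly supported functions $F_i$ such that $D_i$ is a Liouville domain for $\Lambda+dF_i$. The first pair is given by Lemma~\ref{lem:domain}.

Suppose that $D_i$ and $F_i$ are chosen. The Liouville field of $\Lambda+dF_i$ equals $Z$ outside a compact set, so it is complete. Let $K_i$ be the image of $D_i$ under its time one flow. By Lemma~\ref{lem:domain}, choose $D_{i+1}$ whose interior contains $K_i$ and the $i$-th term of a fixed compact exhaustion. The Liouville condition involves the primitive only near $\p D_{i+1}$. So we may take $F_{i+1}=F_i$ near $K_i$.

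The limit primitive makes every $D_i$ a Liouville domain. Its trajectories need time at least $1$ to pass from $\p D_i$ to $\p D_{i+1}$, so its field is complete. Thus $V\times\R^{2N}$ is convex for all $N\geq4n$.

Each stabilization of $V$ has an exhausting Morse function with indices at most $2n$. By Theorem~\ref{thm:EOY} the manifold $V\times\R^{2N+2}$ is flexible Weinstein, and by Theorem~\ref{thm:CE} it is subcritical.

If $V$ is contractible, this manifold is contractible and simply connected at infinity, and hence diffeomorphic to Euclidean space \cite{St}. Non-degenerate $2$-forms on Euclidean space which induce the same orientation are homotopic. Theorem~\ref{thm:CE} now gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Lift a metric and a triangulation of $M$ to its universal cover $V$. The lifted form is exact, say $\om=d\lambda_0$. Let $\rho$ be one plus the edge distance from a base vertex. It suffices to find a primitive of size $O(\rho)$, since its Liouville field is complete. By Sikorav's theorem \cite{Si}, such a primitive exists if
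\begin{equation}\label{eq:weight}
\Bigl|\int_\gamma\lambda_0\Bigr|\leq C\,\ell_\rho(\gamma)
\end{equation}
for all finite simplicial $1$-cycles $\gamma$, where $\ell_\rho$ is the length weighted by $\rho$. A cycle is a positive combination of edge loops without cancellation, so we may assume that $\gamma$ is a loop.

By the assumption on the Dehn function, the integral of $\lambda_0$ over a loop of length $\ell$ is $O(\ell^2)$. Let $x$ be the initial vertex of $\gamma$. If $\gamma$ has length at most $\rho(x)/2$, then \eqref{eq:weight} follows at once.

Otherwise cut $\gamma$ into consecutive arcs, where an arc starting at $y$ has length $\lceil\rho(y)/2\rceil$, except that the last one may be shorter. Joining the ends of such an arc to the base vertex by shortest paths gives a loop with integral $O(\rho(y)^2)$. For an arc of full length, this is bounded by a constant times its weighted length. For the last arc $\rho(y)=O(\rho(x))$, so its contribution is bounded using the first arc. Summing gives \eqref{eq:weight}.
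\end{proof}

\section{Proof of Theorem~\ref{thm:closed}}\label{sec:closed}

The manifolds $M$ and $M'$ have the same dimension, and $[\om']$ is decomposable. Choose $m$ for which Lemma~\ref{lem:scaling} applies to both, and apply Section~\ref{sec:model} to $M\times\R^{2m}$ and $M'\times\R^{2m}$. For all large $k$ we obtain scalings of
\[
X=M\times\R^{2k},\qquad X'=M'\times\R^{2k},
\]
with $[\Omega_t]=t[\om]$ and $[\Omega'_t]=t[\om']$. The forms $\Omega_1$ and $\Omega'_1$ are the product forms.

The bundles $(TX,\Omega_t)$ are isomorphic for all $t$, and likewise for $X'$. Hence for large $k$ the map $h\times\id$ is covered by a formal map $\Phi$ in the sense of Section~\ref{sec:flex}. Since $h$ is a homotopy equivalence, $\Phi$ has a homotopy inverse $\Phi'$ among formal maps.

A \emph{block} in $X$ is the product of $M$ with a closed ball centered at the origin, and similarly in $X'$. A \emph{conformal embedding} of a block $A$ with factor $c\in(0,1]$ is an embedding
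\[
e\colon A\times[0,1]\to X'\times[0,1],\qquad e(z,t)=(e_t(z),ct),\qquad e_t^*\Omega'_{ct}=c\,\Omega_t .
\]
We call it \emph{normalized} if $c=1$. By (S3), composing $e$ with the time $-\log c$ flow of the scaling of $X'$ gives a normalized embedding $\overline e$.

The \emph{formal class} of $e$ is the homotopy class of $c^{-1/2}de_0$. It is unchanged by isotopy and by normalization. As $A$ is a deformation retract of $X$, we regard it as a class of formal maps on $X$. In these definitions and in the next two lemmas, the source and the target may each be either of $X$ and $X'$.

\begin{lemma}\label{lem:compress}
For every block $A\subset X$ there are an isotropic $\Gamma\subset(X,\Omega_0)$ as in Lemma~\ref{lem:germ} and a path $\psi^s$, $s\geq0$, of conformal embeddings of $A$ into $X$, with the following properties. The map $\psi^0$ is the inclusion, and every neighborhood of $\Gamma\times\{0\}$ contains the image of $\psi^s$ for all large $s$.
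\end{lemma}

\begin{proof}
First follow the backward flow of $Z$, and then the flow $S^\tau$, as in Lemma~\ref{lem:shear}. The $u$-coordinates of the resulting compact set lie in a compact domain $U_0\subset U$. Now follow the backward flow of $Y$. By Lemma~\ref{lem:field} it is defined for all time and fixes $u$, and $\xi$ and $t$ tend to zero exponentially. Along it $P$ satisfies $dP/ds=-P-b$ with $b\to0$, so $P\to0$ as well. The convergence is uniform. We may therefore take
\[
\Gamma=\{u\in U_0,\ \xi=0,\ P=0\}
\]
on the level $t=0$. It is isotropic because $\mu_0$ vanishes on it, and $2\dim\Gamma+2=2N+2\leq\dim X$.
\end{proof}

The union of the images of all $\psi^s$ is relatively compact. Choose a block $A^+$ whose interior contains $\Gamma$ and the projection of this union to $X$.

\begin{lemma}\label{lem:blocks}
Let $A$ be a block.
\begin{enumerate}
\item Every formal class contains a normalized embedding of $A$.
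\item If two normalized embeddings of $A^+$ have the same formal class, then their restrictions to $A$ are isotopic through normalized embeddings.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma~\ref{lem:germ} gives a germ $e$ along $\Gamma$ in the given class. For large $s$ the composition $e\circ\psi^s$ is defined. Its normalization is the required embedding.

(2) Denote the two embeddings by $e$ and $e'$. The paths $\overline{e\circ\psi^s}$ and $\overline{e'\circ\psi^s}$ start at their restrictions to $A$. Lemma~\ref{lem:germ} joins the germs of $e$ and $e'$ by a path $e^\tau$, defined on a fixed neighborhood of $\Gamma\times\{0\}$. For large $s$, the path $\tau\mapsto\overline{e^\tau\circ\psi^s}$ connects the two previous paths.
\end{proof}

\begin{lemma}\label{lem:extend}
A path of symplectic embeddings $g^s\colon A\to(X,\Omega_1)$ of a block, starting at the inclusion, extends to a path of symplectomorphisms of $(X,\Omega_1)$ starting at the identity.
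\end{lemma}

\begin{proof}
The velocity of the path is dual to a closed $1$-form on $g^s(A)$. The projection $g^s(A)\to M$ is a homotopy equivalence. So this form equals $\gamma_s+dH_s$, where $\gamma_s$ is a closed form pulled back from $M$. Extend $H_s$ to a compactly supported function. For the product form $\Omega_1$, the field dual to $\gamma_s$ is tangent to the compact factor $M$. Hence the field dual to $\gamma_s+dH_s$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We use Mazur's back-and-forth construction \cite{Ma}, as in \cite{EG,EOY}. Put $(X_i,\Phi_i)=(X,\Phi)$ for odd $i$ and $(X_i,\Phi_i)=(X',\Phi')$ for even $i$. We construct
\begin{itemize}
\item blocks $A_i\subset X_i$ of radius at least $i$;
\item normalized embeddings $e_i$ of $A_i^+$ into $X_{i+1}$ in the class of $\Phi_i$;
\item symplectic embeddings $f_i\colon A_i\to X_{i+1}$ for the product forms, symplectically isotopic to $e_i|_{A_i\times\{1\}}$,
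\end{itemize}
such that $f_i(A_i)\subset A_{i+1}$ and $f_{i+1}\circ f_i$ is the inclusion.

Choose $A_1$, take $e_1$ from Lemma~\ref{lem:blocks}(1), and let $f_1=e_1|_{A_1\times\{1\}}$. Suppose that $A_i,e_i,f_i$ are given. Choose $A_{i+1}$ large enough to contain the image of $e_i$ on every level, and the whole isotopy from $e_i|_{A_i\times\{1\}}$ to $f_i$. Take $e_{i+1}$ from Lemma~\ref{lem:blocks}(1).

The composition $e_{i+1}\circ e_i$ is defined on $A_i^+$ and has the formal class of the inclusion. By Lemma~\ref{lem:blocks}(2), its restriction to $A_i$ is isotopic to the inclusion. So on the level $t=1$ the embedding $e_{i+1}\circ f_i$ is symplectically isotopic to the inclusion. By Lemma~\ref{lem:extend} it is the restriction of a symplectomorphism $G$ of $X_i$ which is symplectically isotopic to the identity. Put $f_{i+1}=G^{-1}\circ e_{i+1}|_{A_{i+1}\times\{1\}}$. This completes the induction.

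On $A_i$ we have $f_{i+2}=f_{i+2}\circ f_{i+1}\circ f_i=f_i$. Thus the maps with odd indices define a symplectic map $X\to X'$, and those with even indices define its inverse. The first map extends $f_1$, so it is homotopic to $h\times\id$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cancel}}\label{sec:cancel}

We compare a mapping torus with a product. The idea of distinguishing such manifolds by flux is due to Seidel \cite{Se3}.

Let $C$ be a complex curve of genus two. Let $F\subset C\times C\times C$ be a smooth divisor in a high power of an exterior product of ample line bundles, with the restriction $\om_F$ of a product K\"ahler form. The class $[\om_F]$ is decomposable. By the Lefschetz theorem $\pi_1(F)=\pi_1(C)^3$, which has trivial center.

For a high power, $F$ degenerates to a surface with an $A_2$ singularity. Hence it contains an $A_2$ Milnor fiber $W$, see \cite{Se1}. This is a simply connected Liouville domain which retracts onto two Lagrangian spheres $\Sigma$ and $L$ meeting transversely at one point. Let $\varphi$ be the square of the Dehn twist about $\Sigma$, supported in $W$. Define
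\[
M=(F\times\R\times S^1)\big/\bigl((w,x+1,y)\sim(\varphi(w),x,y)\bigr),\qquad M'=F\times T^2,
\]
both with the form $\om_F+dx\wedge dy$.

\medskip
\noindent{\bf Step 1.} \emph{The stabilizations are symplectomorphic.}

By \cite{Se2}, the pair $(\om_F,\varphi)$ can be deformed inside a tubular neighborhood $\nu$ of $\Sigma$ to a pair in which the map is symplectically isotopic to the identity inside $\nu$. This gives a diffeomorphism $h\colon M\to M'$ which preserves the homotopy class of almost complex structures and is the identity outside the part lying over $\nu$.

The difference of the two symplectic classes therefore comes from $H^2_c(\nu\times T^2;\R)$. This space is spanned by the Poincar\'e dual of $\Sigma\times T^2$. The difference vanishes on $\Sigma$, while $\Sigma\cdot\Sigma=-2$ in $F$, so the difference is zero. The class of $M'$ is decomposable, and Theorem~\ref{thm:closed} applies. Note also that both forms vanish on $\pi_2$.

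\medskip
\noindent{\bf Step 2.} \emph{If $M$ and $M'$ are symplectomorphic, then the map of $M$ which acts by $\varphi$ on each fiber is Hamiltonian.}

Every central element of $\pi_1(M')=\pi_1(F)\times\mathbb Z^2$ is the orbit class of a loop of translations. So under our assumption every central element of $\pi_1(M)$ is the orbit class of a loop of symplectomorphisms. Apply this to the class $\gamma$ of the $x$-circle through a point of $F\setminus W$.

The flux of the resulting loop takes a closed curve $\delta$ to the area of a torus with sides $\gamma$ and $\delta$. This area does not depend on the torus, because the form vanishes on $\pi_2$. The group $\pi_1(M)$ is generated by curves in $(F\setminus W)\times T^2$, and for these curves the flow of $\p_x$ sweeps out such a torus in unit time. So this flow has the same flux as the loop. Its time one map, which is the fiberwise $\varphi$, is thus the end of a path of zero flux. Hence it is Hamiltonian, see \cite[Chapter~10]{MS}.

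\medskip
\noindent{\bf Step 3.} \emph{The fiberwise $\varphi$ is not Hamiltonian.}

Consider the Lagrangians $L_i=\varphi^i(L)\times\{0\}\times S^1\subset M$. They are $\pi_1$-injective, so they bound no disks of nonzero area. Their Floer cohomology over the Novikov field of characteristic two is therefore defined and invariant under Hamiltonian isotopy.

All $L_i$ are exact Lagrangians in the Liouville domain $D$ obtained by rounding the corners of $W\times[-\frac14,\frac14]\times S^1$. This domain lifts to the exact covering $\widetilde F\times\R\times S^1$ of $M$, and the lift is an exact embedding. Choose the perturbations inside $D$, and an almost complex structure of contact type near $\p D$. Every Floer strip lifts to the covering with boundary in the lift of $D$. By the integrated maximum principle \cite[Lemma~7.2]{AS} it stays there. Hence
\[
HF_M(L_0,L_i)\cong HF_W(L,\varphi^i(L))\otimes H^*(S^1).
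\]
The rank of $HF_W(L,\varphi^i(L))$ tends to infinity with $i$, see \cite{KS}. So the $L_i$ are not all Hamiltonian isotopic. Together with Step~2, this shows that $M$ and $M'$ are not symplectomorphic. \hfill$\Box$

\end{document}
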